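\documentclass[12pt,oneside,reqno]{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\dH}{d_{\mathrm{Hof}}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\coker}{coker}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{theox}{Theorem}
\renewcommand{\thetheox}{\Alph{theox}}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{question}[theo]{Question}
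\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{subsection}

\title{Gysin sequences and the Hofer geometry of $\R P^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the space of Lagrangians Hamiltonian isotopic to $\R P^n$ in $\C P^n$ has infinite Hofer diameter for every $n\geq 11$. This settles the higher-dimensional equator problem in all but finitely many dimensions. The method compares action-filtered Gysin sequences in mod $2$ cohomology and in $K$-theory.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Historical context}

Hofer's metric on the group of Hamiltonian diffeomorphisms \cite{Hof90} induces a metric $\dH$ on the Hamiltonian orbit $\mathcal L(L)$ of a closed Lagrangian $L$, as Chekanov showed \cite{Che00}. The first question about its large-scale geometry is whether it is bounded. Unboundedness was proved by Khanevsky for diameters of the disk \cite{Kha09}, by Seyfaddini for the real part of a ball \cite{Sey14}, and by Usher \cite{Ush13} and Zapolsky \cite{Zap13} for several classes of closed Lagrangians.

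The equator $\R P^1\subset\C P^1$ resisted for much longer. Only recently did Polterovich--Shelukhin \cite{PS26} prove that its orbit has infinite diameter. Their proof uses braids and a symmetric product of the sphere, both of which are specific to surfaces. The same question can be asked in every dimension.

\begin{question}[Equator problem in higher dimensions]\label{question}
Does the Hamiltonian orbit $\mathcal L(\R P^n)$ of $\R P^n\subset\C P^n$ have infinite Hofer diameter?
\end{question}

To our knowledge, the answer was not known for any $n\geq2$. The usual lower bounds for $\dH$ are of no help: Kislev--Shelukhin \cite{KiS21} showed that the spectral norm and the boundary depth are bounded on $\mathcal L(\R P^n)$. One may try instead to find a Hofer-Lipschitz quasimorphism that vanishes on the stabilizer of $\R P^n$. Kawamoto--Shelukhin \cite{KS24} found two distinct Entov--Polterovich quasimorphisms on $\Ham(\C P^n)$, with coefficients in $\F_2$ and in $\C$. However, they already differ on flows supported away from $\R P^n$, so their difference gives no information about the orbit.

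\subsection{Main result}

We answer Question \ref{question} positively for $n\geq11$. The Fubini--Study form is scaled to give a line area $1$. Write
\[
\C^{n+1}=\Mat_{3\times4}(\C)\oplus\C^{n-11}
\]
and consider the continuous function
\begin{equation}\label{def h}
h:\C P^n\to[0,1],\qquad h([A,w])=\frac{\|A\|_{\op}^2}{|A|^2+|w|^2},
\end{equation}
where $\|\cdot\|_{\op}$ is the operator norm and $|\cdot|$ is the Euclidean norm.

\begin{theox}\label{thmA}
For every $n\geq11$, the space $\mathcal L(\R P^n)$ has infinite Hofer diameter. More precisely, let $0<\varepsilon<\frac1{n+1}$ and let $F$ be a smooth function on $\C P^n$ with $h\leq F\leq h+\varepsilon$. Then, for all $s,s'\in\R$,
\[
\Big(\frac1{n+1}-\varepsilon\Big)|s-s'|\ \leq\ \dH\big(\phi_F^s(\R P^n),\phi_F^{s'}(\R P^n)\big)\ \leq\ (1+\varepsilon)|s-s'|.
\]
\end{theox}

\begin{remark}
\begin{enumerate}
\item Together with \cite{KiS21}, this shows that $\mathcal L(\R P^n)$ contains a bi-Lipschitz line for the Hofer metric although it is bounded for the spectral metric.
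\item We do not settle the cases $2\leq n\leq10$. See Section \ref{discussion}.
\end{enumerate}
\end{remark}

\subsection{Strategy}

Our starting point is Kawamoto's comparison of the spectral invariants of a symplectic manifold and a Donaldson divisor \cite{Kaw24}, which builds on \cite{Bir01,BK13,Bor12}. There, Hamiltonians and Lagrangians are lifted through a circle bundle, and the Gysin sequence is equipped with the action filtration. Once its connecting map is understood, spectral invariants can be compared up to a bounded error, which disappears under homogenization. We follow this scheme. The theorems of \cite{Kaw24} have complex coefficients, so we prove directly the versions that we need.

Lift a Hamiltonian on $\C P^n$ to a homogeneous Hamiltonian on $\C^{n+1}$. Its action functional is even, so the sets where it is negative and where it is positive carry free involutions. We measure them by their genus, that is, by the least $d$ for which they admit an odd map to $S^{d-1}$. Subtract the genus for the zero Hamiltonian and ignore bounded errors. The proof then has three steps.
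\begin{enumerate}
\item If the time-one map preserves $\R P^n$, the two sets are homology spheres and their genera add up to at most zero (Section \ref{sec stab}).
\item For the Hamiltonian $kh$, the negative set has genus at least $10k$. This comes from the Gysin sequence in equivariant $K$-theory (Section \ref{sec K}).
\item For $kh$, the positive set has genus at least $-8k$. For $n=15$ we use the Lagrangian $PU(4)\subset\C P^{15}$, its lift $U(4)$, and mod $2$ Gysin sequences filtered by the area of holomorphic disks on $U(4)$ (Section \ref{sec filtered}). Reduction along the Donaldson divisors $\C P^{n-1}\subset\C P^n$ gives the other dimensions (Section \ref{sec reduction}).
\end{enumerate}
Since $10>8$, the function $kh$ is far from every Hamiltonian whose time-one map preserves $\R P^n$.

Several ingredients are borrowed. The use of homogeneous functions and the mod $2$ index for $\R P^n$ goes back to Givental \cite{Giv90} and Chang--Jiang \cite{CJ90}. That $K$-theory can give stronger Borsuk--Ulam theorems than cohomology is familiar from Stolz \cite{Sto89} and Furuta \cite{Fur01}. The third step is a topological counterpart of Iriyeh's computation of the Floer homology of $PU(4)$ \cite{Iri17}. The idea of playing two coefficient theories against each other appears in \cite{KS24}.

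\section{Preliminaries}

We write $\zeta=e^{2\pi it}$ and $\partial=\frac1{2\pi i}\frac d{dt}$. Brackets $\langle\cdot,\cdot\rangle$ denote real inner products, and $\|\cdot\|$ is the $L^2$-norm on $[0,1]$. Cohomology is \v Cech cohomology, with coefficients in $\F_2$ unless others are indicated.

\subsection{Hofer's metric and lifted Hamiltonians}\label{sec lift}

For $L,L'\in\mathcal L(\R P^n)$, the distance $\dH(L,L')$ is the infimum of $\int_0^1(\max K_t-\min K_t)\,dt$ over Hamiltonians $K$ with $\phi_K^1(L)=L'$. It is invariant under $\Ham(\C P^n)$. If $\dH(L,L')<\delta$, we may choose such a $K$ with $0\leq K\leq\delta$, by reparametrizing time and adding a function of $t$.

Let $V$ be a Hermitian vector space. A continuous function $P$ on $V$ is called \emph{homogeneous} if $P(\lambda z)=\lambda^2P(z)$ for all $\lambda\in\R$. The \emph{lift} of a Hamiltonian $F$ on $\C P^n$ is the homogeneous Hamiltonian
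\[
G(t,z)=|z|^2F(t,[z])
\]
on $\C^{n+1}$. On the ball $\C P^{n+1}\setminus\C P^n$, this is the lift of \cite{Bor12,Kaw24} without the cut-off near the skeleton. The lift of \eqref{def h} is
\[
H(A,w)=\|A\|_{\op}^2 .
\]

If $F$ is smooth, then $G$ is smooth away from the origin and $\nabla G$ is globally Lipschitz. The equation $\partial z=\frac12\nabla G(t,z)$ defines a $\C^*$-equivariant symplectic flow $\Phi_G^t$ on $\C^{n+1}\setminus0$ that covers $\phi_F^t$. Adding a constant $\alpha$ to $F$ multiplies $\Phi_G^1$ by $e^{2\pi i\alpha}$.

\begin{lemma}\label{linear image}
Suppose that $\phi_F^1(\R P^n)=\R P^n$. After adding a constant in $[0,1)$ to $F$, we have $\Phi^1_G(\R^{n+1})=\R^{n+1}$.
\end{lemma}

\begin{proof}
The image of $\R^{n+1}\setminus0$ is a connected Lagrangian cone. Its points have the form $e^{i\beta}q$ with $q$ real, where $\beta$ is locally a smooth function on the cone. The Liouville form vanishes on a Lagrangian cone, and here it is a constant multiple of $|q|^2d\beta$. Hence $\beta$ is constant.
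\end{proof}

\begin{definition}
Let $P$ be a homogeneous function on $V$ and let $c\geq2$ be an integer. The action of an $L^2$-loop $U=\sum_{j>-c}U_j\zeta^j$ in $V$ is
\[
\A_P(U)=\sum_j j|U_j|^2-\int_0^1P(U(t))\,dt\ \in\ \R\cup\{+\infty\}.
\]
We denote by $N_c(P)$ the set of such loops $U\neq0$ with $\A_P(U)\leq-\|U\|^2$. It has the $L^2$-topology and the free involution $U\mapsto-U$.
\end{definition}

If $P$ is invariant under the unit complex numbers and $r\leq c-2$ is an integer, multiplication by $\zeta^r$ gives an odd homeomorphism
\begin{equation}\label{shift}
N_c(P-r|z|^2)\cong N_{c-r}(P).
\end{equation}

\subsection{Genus and index}

Let $X$ be a metrizable space with a free involution. Its \emph{genus} $\gen X$ is the least $d$ for which there is an odd continuous map $X\to S^{d-1}$. If $X$ is compact, let $x\in H^1(X/\pm)$ be the class of the double cover. The \emph{index} $\ind X$ is the least $d$ with $x^d=0$. For general $X$ we take the supremum over compact invariant subsets.

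Both invariants are monotone under odd maps, and $\ind X\leq\gen X$. For compact $X$ and an odd map $f:X\to\R^d$, we have the standard properties \cite{FR77}
\begin{equation}\label{index facts}
\ind f^{-1}(0)\geq\ind X-d,\qquad \ind(X*S^{d-1})=\ind X+d .
\end{equation}
The first holds because $x^d$ vanishes on $X\setminus f^{-1}(0)$. The second is the Thom--Gysin isomorphism for the sum of $d$ sign representations, whose Euler class is $x^d$.

\begin{lemma}\label{homology sphere}
Let $X$ be a finite complex with a free cellular involution. If $X$ has the integral homology of $S^{i-1}$, then $\gen X\leq i+2$.
\end{lemma}

\begin{proof}
We may assume $i\geq1$, since $X$ is empty otherwise. For a $\Z[\Z/2]$-module $\Gamma$, let $\Gamma'$ be the kernel of $\Gamma\otimes\Z[\Z/2]\to\Gamma$. For $j\geq i$ we have
\[
H^j(X/\pm;\Gamma\otimes\Z[\Z/2])=H^j(X;\Gamma)=0 ,
\]
so $H^j(X/\pm;\Gamma)$ injects into $H^{j+1}(X/\pm;\Gamma')$. By descending induction on $j$, these groups vanish for all $\Gamma$ and all $j\geq i$. The obstructions to an odd map $X\to S^{i+1}$ lie in $H^j(X/\pm;\pi_{j-1}(S^{i+1}))$ with $j\geq i+2$, so they vanish.
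\end{proof}

\subsection{Holomorphic disks on $U(4)$}\label{sec disks}

The group $U(4)\subset\Mat_{4\times4}(\C)$ is the circle bundle over the Lagrangian $PU(4)\subset\C P^{15}$. Let $\D$ be the open unit disk, with coordinate $\zeta$. A \emph{rational inner function} is a rational $4\times4$ matrix $B(\zeta)$ that has no poles in $\overline\D$ and is unitary on the boundary. Its \emph{degree} is the winding number of $\det B$. On the boundary we have
\begin{equation}\label{area}
\|B\|^2=4,\qquad \sum_jj|B_j|^2=\int_0^1\operatorname{tr}(\partial B\,B^{-1})\,dt=\deg B .
\end{equation}
Let $\B_d$ be the space of rational inner functions of degree at most $d$, with the $L^2$-topology. We use two classical theorems.
\begin{enumerate}
\item (Potapov \cite{Pot55}.) The rational inner functions of degree $j$ are the products
\[
u\prod_{i=1}^j(b_{a_i}p_i+1-p_i),\qquad b_a(\zeta)=\frac{\zeta-a}{1-\bar a\zeta},
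\]
where $u\in U(4)$, $a_i\in\D$, and the $p_i$ are orthogonal projections of rank one.
\item (Beurling--Lax \cite{Lax59}.) Associate to $B$ the module of row vectors $v\in\C[\zeta]^4$ for which $vB^{-1}$ is holomorphic on $\D$. This identifies the rational inner functions of degree $j$, modulo left multiplication by $U(4)$, with the set $\mathrm{Quot}^j$ of submodules of $\C[\zeta]^4$ of codimension $j$ whose quotient is supported in $\D$.
\end{enumerate}
For $|a|=1$ put $b_a=-a$. Then $b_a$ depends continuously in $L^2$ on $a\in\overline\D$, and Potapov's formula defines a continuous surjection
\begin{equation}\label{potapov}
U(4)\times(\overline\D\times\C P^3)^d\longrightarrow\B_d .
\end{equation}
In particular $\B_d$ is compact.

\begin{lemma}\label{nullhomotopy}
The inclusion $\B_d\to\B_{d+4}$ is null-homotopic.
\end{lemma}

\begin{proof}
The path $b_aB$, $a\in[-1,0]$, joins $B$ to $\zeta B$. Continue with
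\[
B^s=(\zeta B+s)(1+s\zeta B)^{-1},\qquad s\in[0,1).
\]
These are rational inner functions of constant degree. Since $B^s(0)=s\cdot\mathrm{Id}$, we have $\|B^s-\mathrm{Id}\|^2=8-8s$. So the homotopy extends to $s=1$ by the constant $\mathrm{Id}$.
\end{proof}

\section{Proofs}

\subsection{Statement of the main result}

We will deduce Theorem \ref{thmA} from the following estimate.

\begin{theox}\label{thmB}
For each $n\geq11$ there is a constant $C_n$ with the following property. If $F$ is a smooth time-dependent Hamiltonian with $\phi_F^1(\R P^n)=\R P^n$, then for every integer $k\geq1$
\[
\max(F-kh)-\min(F-kh)\ \geq\ \frac k{n+1}-C_n ,
\]
where the extrema are taken over $[0,1]\times\C P^n$.
\end{theox}

\subsection{Hamiltonians that preserve $\R P^n$}\label{sec stab}

\begin{prop}\label{stab prop}
Let $G(t,z)$ be a homogeneous Hamiltonian on $\C^{n+1}$, smooth away from the origin, with $\Phi_G^1(\R^{n+1})=\R^{n+1}$. Let $P_\pm$ be homogeneous functions with $P_-\leq G\leq P_+$. Then, for all sufficiently large $c$,
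\[
\gen N_c(P_-)+\gen N_c(-P_+)\leq4c(n+1)+4 .
\]
\end{prop}

We first recall the saddle point reduction of Amann--Zehnder \cite{AZ80}. Consider $\partial$ as an operator on $L^2([0,1],\C^{n+1})$ with domain
\[
E=\{z\in W^{1,2}:\ z(0)\in\R^{n+1},\ z(1)\in i\R^{n+1}\}.
\]
It is self-adjoint. Its eigenvectors are $e^{2\pi i\lambda t}q$ with $q\in\R^{n+1}$ and $\lambda\in\frac14+\frac12\Z$. The critical points of
\[
\Psi(z)=\langle\partial z,z\rangle-\int_0^1G(t,z)\,dt
\]
are the trajectories of $G$ that belong to $E$.

Let $\ell\geq1$ be a Lipschitz constant of $g=\frac12\nabla G$, and take an integer $c\geq\ell+2\ell^2$. Split $E=E^-\oplus E^0\oplus E^+$ according to $\lambda<-c$, $|\lambda|<c$ and $\lambda>c$. Let $\Pi$ be the projection to $E^0$, which has dimension
\[
M=4c(n+1).
\]
For $\xi\in E^0$, the equation $y=\partial^{-1}(1-\Pi)g(\xi+y)$ has a unique solution $y(\xi)$, because the right-hand side is an $L^2$-contraction. Set $a(\xi)=\Psi(\xi+y(\xi))$. This is a homogeneous function on $E^0$ with Lipschitz gradient $2(\partial\xi-\Pi g(\xi+y(\xi)))$. Its critical points correspond bijectively to those of $\Psi$. Since $\Psi$ is convex along $E^+$ and concave along $E^-$, every $z\in E$ satisfies
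\begin{equation}\label{saddle}
\inf_{z+E^+}\Psi\ \leq\ a(\Pi z)\ \leq\ \sup_{z+E^-}\Psi .
\end{equation}

\begin{lemma}\label{sum of genera}
We have $\gen\{a<0\}+\gen\{a>0\}\leq M+4$.
\end{lemma}

\begin{proof}
A trajectory in $E$ ends in $\R^{n+1}\cap i\R^{n+1}=0$. Thus $0$ is the only critical point of $a$, and by homogeneity $|\nabla a(\xi)|\geq\kappa|\xi|$ for some $\kappa>0$.

Fix a non-zero $v\in\R^{n+1}$ and replace the condition at $t=1$ by $z(1)\in v+i\R^{n+1}$. The substitution $z=w+tv$ turns this into the problem on $E$ for the Hamiltonian
\[
G(t,w+tv)-2\langle v/2\pi i,w\rangle .
\]
Its gradient has the same Lipschitz constant as $\nabla G$ and differs from $\nabla G$ by a bounded amount. So it has a reduced function $a_v$ on $E^0$, and $\nabla a_v-\nabla a$ is bounded.

The new problem has exactly one solution, the trajectory ending at $v$. This trajectory avoids the origin. By the implicit function theorem in $W^{1,2}$, the function $a_v$ is therefore smooth near its critical point. The kernel of the Hessian corresponds to linearized trajectories from $\R^{n+1}$ to $i\R^{n+1}$. There are no non-zero ones, because $\Phi^1_G$ preserves $\R^{n+1}$. Let $i$ be the Morse index.

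Choose a cut-off function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
\[
\tilde a=a+\chi(|\xi|/\rho)(a_v-a).
\]
The difference $\nabla\tilde a-\nabla a$ is bounded uniformly in $\rho\geq1$. For large $\rho$, the only critical point of $\tilde a$ is thus that of $a_v$. Moreover, $\tilde a$ satisfies the Palais--Smale condition and equals $a$ outside a compact set. By Morse theory, $H_*(E^0,\{a\leq-T\};\Z)$ is $\Z$, concentrated in degree $i$, when $T$ is large.

The sets $\Sigma_\pm=\{\pm a\geq0\}\cap S^{M-1}$ are compact $C^1$-manifolds with a common boundary. By homogeneity $\{a\leq-T\}$ is homotopy equivalent to $\Sigma_-$, so $\Sigma_-$ has the integral homology of $S^{i-1}$. By Alexander duality, $\Sigma_+$ has that of $S^{M-i-1}$. Now apply Lemma \ref{homology sphere} to both.
\end{proof}

The next lemma is a form of Clarke's duality \cite{Cla79}. Together with Lemma \ref{sum of genera}, it proves Proposition \ref{stab prop}.

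\begin{lemma}
There are odd continuous maps $N_c(P_-)\to\{a<0\}$ and $N_c(-P_+)\to\{a>0\}$.
\end{lemma}

\begin{proof}
For $U\in N_c(P_-)$ put
\[
z_U=c\sum_{j>-c}\frac{\zeta^j-\zeta^{-c}}{j+c}\,U_j .
\]
This path vanishes at both ends, so it lies in $E$, and $(\partial+c)z_U=cU$. The Lipschitz bound gives, pointwise,
\[
G(t,z)\geq G(t,U)-2\ell|U||z-U|-\ell|z-U|^2 .
\]
Since $\ell^2/(c-\ell)\leq\frac12$, it follows that
\[
c|z|^2+G(t,z)\geq2c\langle U,z\rangle-c|U|^2+P_-(U)-\tfrac12|U|^2 .
\]
Integrate and complete the square. For all $z\in E$ we obtain
\[
\Psi(z)\leq\langle(\partial+c)(z-z_U),z-z_U\rangle+\sum_j\Big(c-\frac{c^2}{j+c}\Big)|U_j|^2-\int_0^1P_-(U)\,dt+\tfrac12\|U\|^2 .
\]
The first term is non-positive on $z_U+E^-$, and $c-\frac{c^2}{j+c}=j-\frac{j^2}{j+c}\leq j$. By \eqref{saddle},
\[
a(\Pi z_U)\leq\A_{P_-}(U)+\tfrac12\|U\|^2<0 .
\]
The map $U\mapsto\Pi z_U$ is linear and bounded, so it is the first map required.

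For $U\in N_c(-P_+)$, repeat the computation with $-\partial$, $-G$ and the loop $U(-t)$. This exchanges $E^+$ and $E^-$. With $z'_U=c(c-\partial)^{-1}U(-t)$, the other half of \eqref{saddle} gives $-a(\Pi z'_U)\leq\A_{-P_+}(U)+\frac12\|U\|^2<0$.
\end{proof}

\subsection{The Gysin sequence in $K$-theory}\label{sec K}

\begin{prop}\label{K prop}
For $n\geq11$, $k\geq1$ and $c\geq2$,
\[
\gen N_c(kH)\geq2(c-1)(n+1)+10k-1 .
\]
\end{prop}

\begin{proof}
We first map a sphere bundle into $N_c(kH)$. A point of $\C P^2$ is a rank one orthogonal projection $p$ of $\C^3$. It defines a projection $\hat p(A,w)=(pA,0)$ of $V=\C^{n+1}$, and
\begin{equation}\label{projection bound}
\langle\hat pz,z\rangle\leq H(z).
\end{equation}
The images of the projections $\hat p$ form the bundle $\mathcal O(-1)^{\oplus4}$ over $\C P^2$.

For $(p_1,\dots,p_k)\in Y=(\C P^2)^k$, define unitary loops by
\[
\gamma_0=1,\qquad\gamma_i=\gamma_{i-1}\cdot(\zeta\hat p_i+1-\hat p_i).
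\]
Let $W$ be the space of loops in $V$ with Fourier modes in $\{1-c,\dots,-1\}$, and let $\mathcal E\to Y$ be the bundle with fibre $W\oplus\hat p_1V\oplus\dots\oplus\hat p_kV$. To a vector $(u,v_1,\dots,v_k)$ of $\mathcal E$ assign the loop
\[
U=u+\sum_{i=1}^k\gamma_{i-1}v_i .
\]
All its modes exceed $-c$. The loops $\gamma_l^{-1}u$, and the loops $\gamma_l^{-1}\gamma_{i-1}v_i$ with $l\geq i$, have only negative modes. This has two consequences. The summands of $U$ are mutually orthogonal, so $U\neq0$ for a non-zero vector. Also, $U'=\gamma_k^{-1}U$ has only negative modes.

We have $(\partial\gamma_k)\gamma_k^{-1}=\sum_i\gamma_{i-1}\hat p_i\gamma_{i-1}^{-1}$. At each time, every summand is again a projection of the form $\hat p$. So \eqref{projection bound} gives
\[
\langle\partial U,U\rangle\leq\langle\partial U',U'\rangle+k\int_0^1H(U)\,dt\leq-\|U\|^2+k\int_0^1H(U)\,dt .
\]
We have obtained an odd map from the sphere bundle $S(\mathcal E)$ to $N_c(kH)$.

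Suppose now that there is an odd map $S(\mathcal E)\to\C^d\setminus0$. Let $\Z/2$ act trivially on $Y$, and let $\sigma$ be the complex sign representation, so that $K_{\Z/2}(Y)=K(Y)[\sigma]/(\sigma^2-1)$. By the Gysin sequence in equivariant $K$-theory \cite{Seg68}, the kernel of
\[
K_{\Z/2}(Y)\to K_{\Z/2}(S(\mathcal E))
\]
is generated by the Euler class $\sum_j(-\sigma)^j\Lambda^j\mathcal E$. The odd map is a nowhere vanishing equivariant section of $\sigma^{\oplus d}$ over $S(\mathcal E)$, so $(1-\sigma)^d$ lies in this kernel.

Put $\sigma=-1$. In the ring $K(Y)=\Z[y_1,\dots,y_k]/(y_1^3,\dots,y_k^3)$, where $1+y_i$ is $\mathcal O(-1)$ on the $i$-th factor, we find that
\[
2^{(c-1)(n+1)}\prod_{i=1}^k(2+y_i)^4\quad\text{divides}\quad2^d .
\]
On the other hand, with rational coefficients,
\begin{equation}\label{five}
(2+y)^{-4}=\frac1{16}-\frac y8+\frac{5}{32}\,y^2\pmod{y^3}.
\end{equation}
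The coefficient of $y_1^2\cdots y_k^2$ in the quotient is therefore $5^k\,2^{d-(c-1)(n+1)-5k}$. It must be an integer, so $d\geq(c-1)(n+1)+5k$. A space of genus at most $2d$ admits an odd map to $\C^d\setminus0$, and the proposition follows.
\end{proof}

\subsection{Filtered Gysin sequence}\label{sec filtered}

By \eqref{area}, the spaces $\B_d$ form the action filtration of the space of holomorphic disks on $U(4)$. This section estimates their index.

\begin{prop}\label{disk index}
There is a constant $C_0$ such that $\ind\B_d\geq8d-C_0$ for all $d\geq0$.
\end{prop}

The group $U(4)$ acts freely on $\B_d$ by left multiplication. Let $Q_d$ be the quotient and $\mathcal V\to Q_d$ the associated bundle of rank $4$. Its mod $2$ Chern classes define a homomorphism
\[
R=H^*(BU(4))=\F_2[e_1,e_2,e_3,e_4]\longrightarrow H^*(Q_d).
\]
Put $\m=(e_1,e_2,e_3,e_4)$.

\begin{lemma}\label{base}
This homomorphism induces an isomorphism $R/\m^{d+1}\cong H^*(Q_d)$.
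\end{lemma}

\begin{proof}
Let $Q^j=Q_j\setminus Q_{j-1}$ be the stratum of degree exactly $j$. The preimage of $\B_j\setminus\B_{j-1}$ under \eqref{potapov} is the set where all $a_i$ lie in $\D$. The restriction of \eqref{potapov} to this set is proper, hence a quotient map. Thus $B\mapsto B(1)$ is continuous on $\B_j\setminus\B_{j-1}$, and it trivializes $\mathcal V$ over $Q^j$. For the same reason, the Beurling--Lax bijection $Q^j\to\mathrm{Quot}^j$ is continuous, where $\mathrm{Quot}^j$ has its usual topology as a subset of a Grassmannian. This bijection is proper, since the support of the quotient module is the zero set of $\det B$. So it is a homeomorphism.

\emph{The ideal $\m^{d+1}$ maps to zero.} This is clear for the point $Q_0$. By induction, a class in $\m^d$ vanishes on $Q_{d-1}$, so it comes from $H_c^*(Q^d)$. The $e_i$ act by zero on this group, because $\mathcal V$ is trivial over $Q^d$.

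\emph{The dimensions agree.} We use the Hermite cell decomposition; compare \cite{Hel86}. A module in $\mathrm{Quot}^j$ is spanned by the rows of a unique lower triangular matrix whose diagonal entries $f_1,\dots,f_4$ are monic and whose entries below $f_i$ have degree less than $\deg f_i$. The only conditions are that the degrees $j_i=\deg f_i$ sum to $j$ and that all roots of the $f_i$ lie in $\D$. Since $\mathrm{Sym}^{j_i}\D$ is homeomorphic to $\C^{j_i}$, fixing $(j_1,\dots,j_4)$ gives an open cell of even dimension.

The number $j_1+\dots+j_i$ is the dimension of the image of the first $i$ summands of $\C[\zeta]^4$ in the quotient module, so it is lower semicontinuous. Hence $Q_d$ has a filtration by closed sets whose successive differences are these cells. It follows that the restrictions $H^*(Q_{d+1})\to H^*(Q_d)$ are surjective, and that
\[
\dim H^*(Q_d)=\#\{(j_1,\dots,j_4):j_1+\dots+j_4\leq d\}=\dim R/\m^{d+1}.
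\]

\emph{The homomorphism is surjective.} Since the action is free, $H^*(Q_d)$ is computed by the Leray spectral sequence of the Borel fibration over $BU(4)$ with fibre $\B_d$. By Lemma \ref{nullhomotopy}, restriction from $d+4$ to $d$ vanishes on every row above the bottom one. So a class of degree $r$ on $Q_{d+4r}$ restricts on $Q_d$ to a class in the image of $R$. Every class on $Q_d$ is such a restriction, by the previous step.
\end{proof}

\begin{proof}[Proof of Proposition \ref{disk index}]
Call an inverse system of modules $(T_d)_{d\geq0}$ \emph{small} if there is a $C$ for which all the maps $T_{d+C}\to T_d$ vanish. Subsystems, quotients and extensions of small systems are small. We may therefore compute kernels and cokernels modulo small systems. This amounts to allowing a bounded shift of the action filtration.

Let $\tau$ be the tautological real line bundle on $\R P^\infty$, with $w_1(\tau)=x$. Consider the complex bundle $\mathcal W=\mathcal V\otimes_\R\tau$ over $Q_d\times\R P^\infty$, and let $Y_d^i$ be its bundle of orthonormal $i$-frames. Then
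\[
Y_d^0=Q_d\times\R P^\infty,\qquad Y_d^4=(\B_d\times S^\infty)/\pm .
\]
Thus $\ind\B_d$ is the order of nilpotence of $x$ on $Y_d^4$. The projection $Y_d^i\to Y_d^{i-1}$ is a sphere bundle with Euler class $c_{5-i}$, where
\[
c_l=c_l(\mathcal W)=\sum_{j=0}^l\binom{4-j}{l-j}e_j\,x^{2(l-j)}\in R[x],\qquad e_0=1 .
\]
The elements $x,c_1,\dots,c_4$ are polynomial generators of $R[x]$. Set $S_0=R[x]$ and $S_i=S_{i-1}/(c_{5-i})$. Then $c_{5-i}$ is not a zero divisor in $S_{i-1}$.

We claim that the natural maps
\begin{equation}\label{comparison}
S_i/\m^{d+1}S_i\longrightarrow H^*(Y_d^i)
\end{equation}
have small kernel and cokernel. For $i=0$ they are isomorphisms by Lemma \ref{base}. For the inductive step, the Gysin sequence gives short exact sequences, compatible with restriction in $d$,
\[
0\to\coker\big(c_{5-i}\mid H^*(Y_d^{i-1})\big)\to H^*(Y_d^i)\to\ker\big(c_{5-i}\mid H^*(Y_d^{i-1})\big)\to0 .
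\]
Modulo small systems, the left term is $S_i/\m^{d+1}S_i$, and the right term is the kernel of $c_{5-i}$ on $S_{i-1}/\m^{d+1}S_{i-1}$. By the Artin--Rees lemma there is a $C$ such that, for all $d$,
\[
c_{5-i}S_{i-1}\cap\m^{d+1+C}S_{i-1}\subset c_{5-i}\,\m^{d+1}S_{i-1}.
\]
As $c_{5-i}$ is not a zero divisor, this says that the right term is small. The claim follows.

Finally, $S_4=\F_2[x]$. In this ring $e_l=\binom4lx^{2l}$, because $\mathcal V=\mathcal W\otimes\tau$ and the Chern classes of $\mathcal W$ have been set to zero. Modulo $2$, this reads
\[
e_1=e_2=e_3=0,\qquad e_4=x^8 .
\]
So \eqref{comparison} for $i=4$ is a map $\F_2[x]/(x^{8(d+1)})\to H^*(Y_d^4)$ with small kernel. Hence there is a $C$ such that $x^j=0$ on $Y^4_{d+C}$ implies $j\geq8(d+1)$. This is the proposition.
\end{proof}

\subsection{Reduction to a hyperplane}\label{sec reduction}

For a homogeneous function $P$ on $V$, define $\widetilde P(z,w)=P(z)$ on $V\oplus\C$. Projectively, this is the lift of a Hamiltonian from the Donaldson divisor $\mathbb P(V)$ to $\mathbb P(V\oplus\C)$. The next lemma is the analogue, for the mod $2$ index, of the reduction formula of \cite{Kaw24}.

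\begin{lemma}\label{reduction}
We have $\ind N_c(\widetilde P)=\ind N_c(P)+2(c-1)$.
\end{lemma}

\begin{proof}
For a loop $U=(U',U'')$ in $V\oplus\C$, we have $\A_{\widetilde P}(U)=\A_P(U')+\A_0(U'')$. Let $T$ be the space of scalar loops with modes in $\{1-c,\dots,-1\}$. It has real dimension $2(c-1)$, and $\A_0\leq-\|\cdot\|^2$ on it.

If $X\subset N_c(P)$ is compact and invariant, the join of $X$ with the unit sphere of $T$ lies in $N_c(\widetilde P)$. By \eqref{index facts}, this gives one inequality.

Conversely, let $X\subset N_c(\widetilde P)$ be compact and invariant, and let $X_0\subset X$ be the zero set of the projection of $U''$ to $T$. On $X_0$ we have $\A_0(U'')\geq0$, so $\A_P(U')\leq-\|U\|^2<0$ and $U'\in N_c(P)$. By \eqref{index facts}, we get $\ind N_c(P)\geq\ind X_0\geq\ind X-2(c-1)$.
\end{proof}

\begin{prop}\label{F2 prop}
For each $n\geq11$ there is a constant $C_n'$ such that, for all $k\geq1$ and $c\geq k+2$,
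\[
\gen N_c(-kH)\geq2c(n+1)-8k-C_n' .
\]
\end{prop}

\begin{proof}
We prove this bound for the index. First let $n=15$, and regard $(A,w)$ as a $4\times4$ matrix with last row $w$. Then $H=1$ on $U(4)$. For a rational inner function $B$, formula \eqref{area} gives
\[
\A_{-kH}(\zeta^{1-c}B)=\deg B+4(1-c)+k .
\]
So $B\mapsto\zeta^{1-c}B$ is an odd map $\B_d\to N_c(-kH)$ for $d=4c-k-8$. Proposition \ref{disk index} gives
\[
\ind N_c(-kH)\geq32c-8k-64-C_0 .
\]
For $n\geq12$, the function $H$ on $\C^{n+1}$ is the lift of the function $H$ on $\C^n$. By Lemma \ref{reduction}, passing from $15$ to any $n\geq11$ changes the index by $2(c-1)(n-15)$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $\Delta=\max(F-kh)-\min(F-kh)$. Add a constant to $F$ to make $\min(F-kh)=0$, and then apply Lemma \ref{linear image}. The lift $G$ of the resulting Hamiltonian satisfies $\Phi_G^1(\R^{n+1})=\R^{n+1}$ and
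\[
kH\leq G\leq kH+r|z|^2
\]
for some integer $r\leq\Delta+2$. For large $c$, Proposition \ref{stab prop} and \eqref{shift} give
\[
\gen N_c(kH)+\gen N_{c-r}(-kH)\leq4c(n+1)+4 .
\]
By Propositions \ref{K prop} and \ref{F2 prop}, the left-hand side is at least
\[
\big(2(c-1)(n+1)+10k-1\big)+\big(2(c-r)(n+1)-8k-C_n'\big).
\]
The terms containing $c$ cancel, and we are left with
\[
2k\leq2(r+1)(n+1)+C_n'+5 .
\]
Since $r\leq\Delta+2$, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Put $L=\R P^n$ and $f(s)=\dH(L,\phi_F^s(L))$. By invariance of $\dH$, the distance in the theorem is $f(s-s')$, and $f$ is even and subadditive. The upper bound follows from $0\leq F\leq1+\varepsilon$.

Let $k\geq1$ and $\delta>f(k)$. Choose a Hamiltonian $K$ with $0\leq K\leq\delta$ and $\phi_K^1(L)=\phi_F^{-k}(L)$. The isotopy $\phi_F^{kt}\phi_K^t$ preserves $L$ at time one. It is generated by
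\[
F'_t=kF+K_t\circ\phi_F^{-kt},
\]
and $0\leq F'-kh\leq k\varepsilon+\delta$. Theorem \ref{thmB} therefore gives
\[
f(k)\geq\Big(\frac1{n+1}-\varepsilon\Big)k-C_n .
\]
For $s>0$ and large integers $m$, we have $mf(s)\geq f(ms)\geq f(\lfloor ms\rfloor)-2$. Dividing by $m$ and letting $m\to\infty$ gives the lower bound.
\end{proof}

\section{Examples}

\begin{enumerate}
\item \emph{An explicit flow.} For $z=(A,w)$, a number $\eta>0$ and an integer $m\geq1$, the function
\[
F([z])=|z|^{-2}\Big(\operatorname{tr}\big((AA^*)^m\big)+\eta^m|z|^{2m}\Big)^{1/m}
\]
is real analytic and satisfies $h\leq F\leq4^{1/m}\max(h,\eta)$. Theorem \ref{thmA} applies to it when $m$ is large and $\eta$ is small.

\item \emph{A case with no gap.} Replace both $\Mat_{3\times4}$ and $\Mat_{4\times4}$ by $\Mat_{2\times2}$, so that $n=3$. Then \eqref{five} becomes $(2+y)^{-2}=\frac14(1-y)$ on $\C P^1$, and $10k$ becomes $4k$. The disks on $U(2)$ turn $-8k$ into $-4k$, so no lower bound results. This is as it should be. The function $h$ is now constant on $PU(2)$, which is a linear copy of $\R P^3$, and so $h$ can be approximated by smooth functions whose flows fix this Lagrangian.
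\end{enumerate}

\section{Discussions}\label{discussion}

\subsection{About the dimension}

The gap between the two estimates comes from the expansion $(1+y)^{-4}=1-4y+10y^2$ on $\C P^2$. The coefficients $4$ and $10$ are even, so the mod $2$ Segre classes of $\mathcal O(-1)^{\oplus4}$ vanish. In $K$-theory the variable $y$ is replaced by $y/2$, and one detects that $10$ is not divisible by $4$. This requires three rows and four columns, which explains the assumption $n+1\geq12$. Our argument leaves the following open.

\begin{question}
Does $\mathcal L(\R P^n)$ have infinite Hofer diameter for $2\leq n\leq10$?
\end{question}

\subsection{Other cohomology theories}

Proposition \ref{stab prop} bounds the genus itself, so it can be combined with any Borsuk--Ulam theorem. We used two cohomology theories and obtained one line. It would be interesting to know whether further theories produce quasi-flats of higher rank in $\mathcal L(\R P^n)$.

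\end{document}
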